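\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{question}[conj]{Question}

\newcommand{\Sn}{\mathcal{S}_n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}

\title{Random reduced words and three-dimensional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we give an exact asymptotic solution for random \textit{reduced words}, the paths in the symmetric group which create one inversion at each step by exchanging two neighbours. For $n\ll\ell\ll n^2$, we prove that $\Sn$ has $(\kappa_*n+o(n))^\ell$ reduced words of length $\ell$, where $\kappa_*=\frac1\pi\int_0^\infty I_0(k)^{-2}dk$ and $I_0$ is the modified Bessel function. In a uniformly chosen such word the particles follow straight lines, and their speed distribution is read off the exit point of a three-dimensional Brownian motion from a cylinder. Replacing the cylinder by other solids of revolution, we obtain closed formulas for the growth of the number of reduced words of a permutation, for an infinite-dimensional family of displacement laws. As applications, we show that typical Mallows permutations account for an exponentially small fraction of reduced words, and we compute the entropy per site of reduced pipe dreams.
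\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Sn$ be the symmetric group on $[n]=\{1,\ldots,n\}$ and let $\Inv(\sigma)$ be the number of inversions of $\sigma\in\Sn$. We picture $\sigma$ as a row of particles, with particle $\sigma(y)$ at site $y$, and we extend it to $\Z$ by the identity. The \textit{letter} $i\in[n-1]$ exchanges the particles at sites $i$ and $i+1$, so a word of length $\ell$ defines a path $\id=\sigma_0,\sigma_1,\ldots,\sigma_\ell$. The word is \textit{reduced} if no two particles are exchanged twice, or equivalently if $\Inv(\sigma_\ell)=\ell$. Denote by $R(\sigma)$ the number of reduced words ending at $\sigma$. Those ending at $(n,\ldots,1)$ are the \textit{sorting networks}. We write $a\ll b$ when $a/b\to0$.

The Mallows distribution with parameter $q$ gives $\sigma$ a probability proportional to $q^{\Inv(\sigma)}$. Corsini~\cite{corsini} coupled these distributions into \textit{Mallows processes}, which also go from the identity to the reversal one inversion at a time, and he asked how such processes relate to random sorting networks. A Mallows process is as random as possible at each fixed time, whereas a uniform reduced word is as random as possible as a path. To compare the two, one has to know how many reduced words there are and what most of them look like. The product formulas behind the theory of random sorting networks do not reach these questions. We answer both in the whole range $n\ll\ell\ll n^2$, which for Mallows permutations is the range $1\ll1/(1-q)\ll n$.

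Start a Brownian motion at the origin of $\R^3$ and stop it when it reaches distance $1$ from the first axis. Let $\Xi$ be its first coordinate at that time. With $I_0$ and $K_0$ the modified Bessel functions, the density $\varphi$ of $\Xi$ and the constant $\kappa_*$ are given by
\begin{align*}
\varphi(\xi)=\frac1\pi\int_0^\infty\frac{\cos(k\xi)}{I_0(k)}\,dk\,,\qquad\kappa_*=\frac1\pi\int_0^\infty\frac{dk}{I_0(k)^2}\approx0.43535\,.
\end{align*}

\begin{thm}\label{thm:uniform}
Let $n\ll\ell\ll n^2$. The number of reduced words of length $\ell$ in $\Sn$ is
\begin{align*}
\big(\kappa_*n+o(n)\big)^\ell\,.
\end{align*}
Choose one of them uniformly, and let $X$ be an independent uniform element of $[n]$. Then, for the topology of uniform convergence,
\begin{align*}
\Big(\frac n\ell\big(\sigma^{-1}_{\lfloor t\ell\rfloor}(X)-X\big)\Big)_{t\in[0,1]}\overset{d}{\longrightarrow}(tV)_{t\in[0,1]}\,,\qquad\textrm{where }V=-\frac1{2\kappa_*}\frac{\varphi'(\Xi)}{\varphi(\Xi)}\,.
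\end{align*}
\end{thm}

Theorem~\ref{thm:uniform} is proved in Section~\ref{subsec:lines}. The cylinder appears because it maximizes an entropy which can be evaluated on other solids as well. Our second result describes this entropy. For $x,y\in\Z$, let
\begin{align*}
D_\sigma(x,y)=\big|\{x'\leq x:\sigma^{-1}(x')>y\}\big|\,.
\end{align*}
For a centred probability measure $\nu$ on $\R$ with non-increasing quantile function $v$, let
\begin{align*}
J_\n(p)=\int_0^pv(p')\,dp'\,,\qquad D_\nu(u)=\int(u'-u)_+\,\nu(du')=\max_{0\leq p\leq1}\big(J_\nu(p)-up\big)\,.
\end{align*}
If $\nu$ is a distribution of speeds, then $J_\nu(p)$ is the flux of the fastest fraction $p$ of the particles. The rate at which particles cross is $\rho(J_\nu)$, where $\rho(J)=2\int_0^1J$. Call $\nu$ \textit{normalized} if $\rho(J_\nu)=1$. We say that a sequence of permutations $\sigma\in\Sn$ has normalized \textit{displacement law} $\nu$ if, with $T=\Inv(\sigma)/n$ and $X$ uniform in $[n]$,
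\begin{align}
1\ll T\ll n\,,\qquad\sum_{y}(\sigma(y)-y)^2=O(nT^2)\,,\qquad\frac1TD_\sigma\big(X,X+\lfloor uT\rfloor\big)\overset{\mathbb P}{\longrightarrow}D_\nu(u)\quad\textrm{for all }u\in\R\,.\label{eq:law}
\end{align}
The last condition says that, in most places, the displacements divided by $T$ are distributed as $\nu$.

A \textit{solid} is a domain $\Omega=\{t\omega:|\omega|=1,\,0\leq t<\varrho(\omega)\}\subset\R^3$, where $\varrho$ is smooth, positive and invariant under rotations about the first axis. Infinite circular cylinders about this axis also count as solids. The boundary of a solid is a union of circles. Exactly one of them cuts off, on the side of the positive axis, a part of harmonic measure $p\in(0,1)$ seen from the origin. Let $r_\Omega(p)$ be its radius, and let
\begin{align*}
J_\Omega(p)=\max\big\{\partial_1u(0):\ u:\Omega\to[0,1]\textrm{ harmonic},\ u(0)=p\big\}\,.
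\end{align*}
Equivalently, $J_\Omega=J_\nu$ where $\nu$ is the law of $\partial_1\log P_\Omega(0,Z)$, with $P_\Omega$ the Poisson kernel and $Z$ the Brownian exit point. Every solid has a unique dilate with $\rho(J_\Omega)=1$.

\begin{thm}\label{thm:solid}
For every normalized $\nu$ there is a constant $\kappa(\nu)$, defined in \eqref{eq:S} below, such that
\begin{align*}
R(\sigma)=\big(\kappa(\nu)n+o(n)\big)^{\Inv(\sigma)}
\end{align*}
along every sequence with displacement law $\nu$. For every solid with $\rho(J_\Omega)=1$,
\begin{align*}
\log\kappa(\nu)\leq2\int_0^1J_\nu(p)\log\frac{r_\Omega(p)}2\,dp\,,
\end{align*}
and equality holds if and only if $J_\nu=J_\Omega$.
\end{thm}

The proof is given in Section~\ref{subsec:given}. For the unit ball we have $J_\Omega(p)=3p(1-p)$ and $r_\Omega(p)=2\sqrt{p(1-p)}$, so the uniform law on $[-3,3]$ has $\kappa=e^{-5/6}\approx0.43460$. Up to scale, this is the distribution of speeds at time $q=1$ in the limit of the Mallows process found in~\cite{AK}. Earlier in that process the displacements are logistic, and we obtain the following comparison.

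\begin{cor}\label{cor:mallows}
Let $\sigma\in\Sn$ be Mallows distributed with $1\ll1/(1-q)\ll n$, and let $\nu$ be the standard logistic law. Then, in probability,
\begin{align*}
\frac1nR(\sigma)^{1/\Inv(\sigma)}\longrightarrow\kappa(\nu)\leq e^{\pi^2/6-5/2}<0.977\,\kappa_*\,.
\end{align*}
\end{cor}

Only $e^{o(\ell)}$ permutations have $\ell\gg n$ inversions. Hence, however a Mallows process is built from adjacent transpositions, with high probability its path lies in a set containing a fraction at most $0.977^\ell$ of the reduced words of its length $\ell$. The logistic law does not come from a solid, and we have no closed form for its constant.

The same solution gives an analogue of Lieb's square ice constant~\cite{lieb}. Fill an array with $k$ rows and $m$ cyclically ordered columns with two kinds of tiles, a crossing and a pair of elbows, so that no row consists only of crossings. The result is a \textit{reduced pipe dream} if no two pipes of its periodic lift cross twice. Let $Z_{m,k}(z)$ be the sum of $z^{\textrm{number of crossings}}$ over reduced pipe dreams.

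\begin{thm}\label{thm:pipes}
For every $z>0$,
\begin{align*}
\lim_{m\to\infty}\lim_{k\to\infty}\frac{\log Z_{m,k}(z)}{mk}=\frac2\pi\int_0^\infty\frac{K_0(t)}{I_0(t)}\,\frac{\sin(zt/2)}t\,dt\,.
\end{align*}
\end{thm}

This is proved in Section~\ref{subsec:values}. For $z=1$ the value is about $0.4271$. Reduced pipe dreams in a staircase are counted by the Schubert specializations $\mathfrak S_\sigma(1,\ldots,1)$, whose maximal growth rate was asked for by Stanley~\cite{shenanigans}. Our last result, proved in Section~\ref{subsec:closed}, improves the upper bound of about $0.37$ recorded in~\cite{APP}. Layered permutations give a lower bound of about $0.293$~\cite{MPP}.

\begin{cor}\label{cor:schubert}
We have $\displaystyle\limsup_{n\to\infty}\frac1{n^2}\log_2\max_{\sigma\in\Sn}\mathfrak S_\sigma(1,\ldots,1)\leq\frac{\kappa_*}{2\log2}<0.3141$.
\end{cor}

The paper has four further parts and a conclusion. Section~\ref{sec:ring} reduces the count of reduced words on a ring to a bilinear recurrence. Section~\ref{sec:solve} solves this recurrence for large rings by potential theory. Section~\ref{sec:line} transfers the solution to a given permutation in $\Sn$, and Section~\ref{sec:uniform} treats uniform reduced words. Open questions are collected in Section~\ref{sec:conclusion}.

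\subsection{Related work}

Sorting networks were counted by Stanley~\cite{stanley} and put in bijection with tableaux by Edelman and Greene~\cite{EG}. Their probabilistic study began in~\cite{AHRV}. The local limit was constructed in~\cite{ADHV,GR}, particle speeds were shown to exist in~\cite{DV}, and Dauvergne~\cite{dauvergne} proved that the speeds are arcsine distributed and that the trajectories are sine curves. Kotowski and Vir\'ag~\cite{KV} counted relaxed networks, which need not be reduced. Adamczak and Kotowski~\cite{AK} found the global and local limits of Corsini's birth Mallows process. Anderson, Panova and Petrov~\cite{APP} simulated reduced pipe dreams, and singled out the non-locality of reducedness as the obstacle to integrable methods.

The algebra of Section~\ref{sec:ring} is due to Lam~\cite{lam06,lam08}, Lapointe and Morse~\cite{LM}, and Berg, Bergeron, Thomas and Zabrocki~\cite{BBTZ}. Its combination with Perron--Frobenius theory on a ring of fixed size follows Lecouvey and Tarrago~\cite{LT}, who relate it to Rietsch's parametrization of totally positive Toeplitz matrices~\cite{rietsch}. The change of variables in Section~\ref{sec:solve} is a version of Ward's correspondence~\cite{ward} between dispersionless Toda fields and axisymmetric harmonic functions, and our barriers are in the spirit of~\cite{BS}. The description of words by max-plus operators is well known; see~\cite{PT} and its references. Locating flat blocks by differentiation, as in Section~\ref{sec:uniform}, is a standard idea for tilings~\cite{CKP} and for first passage percolation~\cite{BGS,verges}.

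\section{Reduced words on a ring}\label{sec:ring}

In this section we fix $m\geq3$ and let a letter $i\in\Z/m\Z$ exchange the sites $y$ and $y+1$ for all $y\equiv i$. Words then generate the affine symmetric group.

\subsection{Flux functions and loops}

Let $\Cc$ be the set of continuous concave functions $J:[0,1]\to[0,\infty)$ with the $L^1$ topology, and write $\|J\|$ for the supremum norm. The formula
\begin{align*}
J(p)=\int_{[0,1]}\min\Big(\frac p{p'},\frac{1-p}{1-p'}\Big)\mu_J(dp')\,,\qquad0<p<1\,,
\end{align*}
is a homeomorphism between finite measures, with the weak topology, and $\Cc$. On $(0,1)$ we have $\mu_J=-p(1-p)J''$, and the total mass of $\mu_J$ is $\rho(J)\geq\|J\|$. In particular the sets $\{\rho\leq C\}$ are compact. If $J(0)=J(1)=0$, then convergence to $J$ is uniform, by concavity. For $f$ vanishing at $0$ and $1$ with $f''$ integrable, Green's formula reads
\begin{align}
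\int\frac{f(p)}{p(1-p)}\,\mu_J(dp)=-\int_0^1J(p)f''(p)\,dp\,.\label{eq:green}
\end{align}
Let $\Cc_m$ consist of those $j\in\Cc$ which vanish at $0$ and $1$ and are affine between multiples of $1/m$. Write $j_a=j(a/m)$, and call $j$ \textit{integral} if all $j_a$ are integers. The mass of $\mu_j$ at $a/m$ is $a(m-a)(2j_a-j_{a-1}-j_{a+1})/m$.

A \textit{colouring} is an $m$-periodic map $c:\Z\to[m]$ which uses each colour once per period. Particles keep their colour as they move, and the letter $i$ is \textit{allowed} when $c(i)<c(i+1)$. A word which is allowed from some colouring is reduced. Conversely, a reduced word is allowed from the colouring which ranks the particles $1,\ldots,m$ by decreasing final position.

A \textit{loop} is an allowed word which returns to its initial colouring. It moves colour $a$ by $m(j_a-j_{a-1})$ sites, where $j_a$ is the net number of particles of colour at most $a$ which cross any given bond. Repeating the loop shows that these displacements are non-increasing in $a$, so the \textit{flux} $j$ is an integral element of $\Cc_m$. Colours $a<b$ are exchanged $(j_a-j_{a-1})-(j_b-j_{b-1})$ times, so the loop has $2\sum j_a=m\rho(j)$ letters.

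For integral $j\in\Cc_m$, let $t_j$ be the affine permutation moving particle $a\in[m]$ by $m(j_a-j_{a-1})$ sites. Its reduced words are exactly the loops of flux $j$ at the colouring $c(a)=a$. We write $R_m(j)$ for their number.

\subsection{A bilinear recurrence}

An \textit{array} is a family $\tau=(\tau_{a,b})_{a,b\geq0,\,a+b\leq m}$ of positive numbers with $\tau_{a,0}=\tau_{0,b}=1$. It is a \textit{solution} if
\begin{align}
\tau_{a,b}^2=\tau_{a-1,b}\,\tau_{a+1,b}+\tau_{a,b-1}\,\tau_{a,b+1}\qquad(a,b\geq1,\ a+b<m)\,.\label{eq:hirota}
\end{align}
Supersolutions and subsolutions are defined by replacing $=$ with $\geq$ and $\leq$. We put
\begin{align*}
F_\tau(a,b)=\frac{\log\tau_{a,b}}{ab}\,,\qquad\langle F_\tau,j\rangle=\sum_{a=1}^{m-1}F_\tau(a,m-a)\,\mu_j(\{a/m\})\quad\textrm{for }j\in\Cc_m\,.
\end{align*}

The \textit{walk of $\tau$} moves from $(a,b)$ as follows. It selects the first or the second coordinate, with probabilities $P$ and $1-P$ proportional to the two products on the right of \eqref{eq:hirota}. If the selected coordinate equals $k$, it becomes $k\pm1$ with probability $(k\pm1)/2k$. The walk never visits the axes, and almost surely reaches every higher level $a+b$.

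\begin{lemma}\label{lem:compare}
Suppose that, at all points below some level, $\tau$ is a subsolution and $\tau'$ is a supersolution. Then $F_{\tau'}-F_\tau$ is superharmonic at these points for the walk of $\tau$.
\end{lemma}

\begin{proof}
Let $u=\log(\tau'/\tau)$, and let $\delta_1^2$ and $\delta_2^2$ be the second differences in the two coordinates. The hypotheses give $Pe^{\delta_1^2u}+(1-P)e^{\delta_2^2u}\leq1$, hence $P\delta_1^2u+(1-P)\delta_2^2u\leq0$. Since $u$ vanishes on the axes, dividing by $2ab$ gives the claim.
\end{proof}

Fix positive numbers $\Delta_1,\ldots,\Delta_{m-1}$, and put $\Delta_0=\Delta_m=1$ and $z_a=(\Delta_a/\Delta_{a-1})^{1/m}$. Let $L$ be the matrix, indexed by colourings, which gives weight $z_a/z_b$ to each allowed letter exchanging colours $a<b$. Its graph is that of the multispecies exclusion process on a ring, so $L$ is irreducible~\cite{lam15}.

\begin{prop}\label{prop:perron}
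There is a unique solution $\tau$ with $\tau_{a,m-a}=\Delta_a$ for all $a$. It depends smoothly on $\Delta$, and $\tau_{1,1}$ is the Perron eigenvalue of $L$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:compare}. For existence, recall that the affine nilCoxeter algebra has generators $u_i$, $i\in\Z/m\Z$, subject to $u_i^2=0$ and to the commutation and braid relations. It has a basis $(u_w)$ indexed by affine permutations. For a proper subset $A\subset\Z/m\Z$, let $u_A$ be the product of the $u_i$, $i\in A$, with $i$ applied before $i+1$. Let $\mathbf h_b=\sum_{|A|=b}u_A$. We use three published facts.
\begin{enumerate}
\item The $\mathbf h_b$ commute~\cite{lam06}. So the Schur function $\mathbf s_{a,b}=\det(\mathbf h_{b-i+k})_{1\leq i,k\leq a}$ is defined for $a,b\geq1$ with $a+b\leq m$.
\item Each such $\mathbf s_{a,b}$ is an $(m-1)$-Schur function~\cite{LM}, and is therefore a non-zero combination of the $u_w$ with non-negative coefficients~\cite{lam08}.
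\item If $a+b=m$, then $\mathbf s_{a,b}=\sum_{|A|=a}u_{w_A}$, where $w_A$ moves the particles in $A+m\Z$ by $b$ sites to the right and the others by $a$ sites to the left~\cite{BBTZ}.
\end{enumerate}
Let $u_i$ act on a colouring by the weighted letter $i$ if this letter is allowed, and by zero otherwise. This is a representation in which $\mathbf h_1$ acts as $L$. Each $u_w$ acts as a non-negative matrix, which is non-zero because every reduced word is allowed from some colouring.

The Perron vector of $L$ is an eigenvector of every $\mathbf s_{a,b}$ by (1), and its eigenvalue $\tau_{a,b}$ is positive by (2). It depends smoothly on $\Delta$, and \eqref{eq:hirota} is the Desnanot--Jacobi identity. In $w_A$, each particle of $A$ overtakes one translate of each other particle. Hence the only term of (3) which survives on a given colouring is the one where $A$ carries the colours $1,\ldots,a$. It rotates the colouring and has weight $(z_1\cdots z_a)^m=\Delta_a$. A permutation matrix has eigenvalue $1$ on any positive eigenvector, so $\tau_{a,m-a}=\Delta_a$.
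\end{proof}

\subsection{The entropy}

For $j\in\Cc_m$, define
\begin{align}
S_m(j)=\inf\Big\{\frac{\tau_{1,1}}m-\langle F_\tau,j\rangle:\tau\textrm{ is a solution}\Big\}\,.\label{eq:Sm}
\end{align}
Given a solution $\tau$, run its walk from $(1,1)$ until it reaches a point $(A,m-A)$. Let $j_\tau\in\Cc_m$ be such that $\mu_{j_\tau}$ is $\tau_{1,1}/m$ times the law of $A/m$.

\begin{prop}\label{prop:ring}
For integral $j\in\Cc_m$ and $t>0$, let $W_t(j)=R_m(j)\,t^{m\rho(j)}/(m\rho(j))!$.
\begin{enumerate}
\item We have $W_t(j)\leq\exp(mt\,S_m(j/t))$.
\item For every $j\in\Cc_m$ there are integral $j^{(t)}$ such that, as $t\to\infty$, we have $j^{(t)}/t\to j$ and $\liminf(mt)^{-1}\log W_t(j^{(t)})\geq S_m(j)$.
\item As a function of the boundary values of $F_\tau$, the number $\tau_{1,1}/m$ has gradient $\mu_{j_\tau}$. The solution $\tau$ attains the infimum defining $S_m(j_\tau)$.
\end{enumerate}
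\end{prop}

\begin{proof}
A loop of flux $j$ has weight $\prod_az_a^{m(j_a-j_{a-1})}=e^{m\langle F_\tau,j\rangle}$. Therefore $\sum_jW_t(j)e^{m\langle F_\tau,j\rangle}$ is a diagonal entry of $e^{tL}$. It is at most $e^{t\tau_{1,1}}$, which gives (1). It also equals $e^{t\tau_{1,1}+o(t)}$, and $\tau_{1,1}$ is a smooth function of the boundary values of $F_\tau$ on all of $\R^{m-1}$. The G\"artner--Ellis lower bound~\cite[Theorem~2.3.6]{DZ} then gives (2), since only polynomially many $j$ have $j/t$ in a bounded set.

Differentiating \eqref{eq:hirota} shows that an infinitesimal variation of $F_\tau$ is harmonic for the walk of $\tau$. As $F_\tau(1,1)=\log\tau_{1,1}$, this identifies the gradient. Finally $\tau_{1,1}$ is convex, being a limit of rescaled logarithms of Laplace transforms, so a critical point in \eqref{eq:Sm} is a minimum.
\end{proof}

We can now define the entropy of $J\in\Cc$ and the constant of Theorem~\ref{thm:solid}:
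\begin{align}
S(J)=\lim_{\eps\downarrow0}\limsup_{m\to\infty}\sup\big\{S_m(j):j\in\Cc_m,\ \|j-J\|_{L^1}\leq\eps\big\}\,,\qquad\kappa(\nu)=e^{S(J_\nu)-1}\,.\label{eq:S}
\end{align}
The function $S$ is upper semicontinuous. Since $(c^{ab}\tau_{a,b})$ is a solution whenever $\tau$ is, we have
\begin{align}
S(cJ)=cS(J)-c\rho(J)\log c\qquad(c>0)\,.\label{eq:scaling}
\end{align}

\section{Solving the recurrence}\label{sec:solve}

In this section we let $m$ tend to infinity. The array $\tau^0_{a,b}=\prod_{i\leq a,\,k\leq b}\frac m{i+k-1}$ is a solution, and its walk has $P=a/(a+b)$. So the array $\tau^g_{a,b}=\tau^0_{a,b}\exp(m^2g(a/m,b/m))$ is a solution when $g$ satisfies the finite difference form of
\begin{align}
x\,e^{g_{xx}}+y\,e^{g_{yy}}=x+y\,,\qquad g(x,0)=g(0,y)=0\,.\label{eq:pde}
\end{align}
We first solve \eqref{eq:pde} on the triangles $\mathcal T_c=\{x,y\geq0:x+y\leq c\}$.

\subsection{Harmonic functions}

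All sets and functions in $\R^3$ considered here are invariant under rotations about the first axis. For $\zeta\in\R^3$, let $\xi$ be its first coordinate and $r$ its distance to the axis. We use the parabolic coordinates
\begin{align*}
\alpha=\tfrac12(|\zeta|-\xi)\,,\qquad\beta=\tfrac12(|\zeta|+\xi)\,.
\end{align*}
A harmonic function $W$ is analytic in $(\xi,r^2)=(\beta-\alpha,4\alpha\beta)$. It is therefore analytic in $(\alpha,\beta)$, including on the two axes and at the origin. Laplace's equation becomes $(\alpha W_\alpha)_\alpha+(\beta W_\beta)_\beta=0$.

\begin{lemma}\label{lem:hodograph}
Let $W$ be harmonic on an open set star-shaped about $0$, with $W(0)=0$. Put $\Phi=\partial_1W$ and $U=|\zeta|\Phi$. Assume that $\Phi+\zeta\cdot\nabla\Phi>0$ and that $\{U\leq c\}$ is compact. Then
\begin{align*}
(x,y)=(-\alpha W_\alpha,\ \beta W_\beta)
\end{align*}
is a diffeomorphism from $\{U\leq c\}$, in the coordinates $(\alpha,\beta)$, onto $\mathcal T_c$, and $x+y=U$. Viewing $\Phi$ as a function of $(x,y)$, the function $g(x,y)=\int_0^x\int_0^y\log\Phi$ is a smooth solution of \eqref{eq:pde}, and
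\begin{align}
g_x-g_y=W+x\log\frac{e\alpha}x-y\log\frac{e\beta}y\,.\label{eq:envelope}
\end{align}
\end{lemma}

\begin{proof}
The chain rule gives $x+y=U$. Laplace's equation says that $x_\alpha=y_\beta$, while $x_\beta=-\alpha W_{\alpha\beta}$ and $y_\alpha=\beta W_{\alpha\beta}$. Hence $\alpha U_\alpha+\beta U_\beta=|\zeta|x_\alpha$. This shows that $x_\alpha$ is the radial derivative $\Phi+\zeta\cdot\nabla\Phi$ of $U$, so the Jacobian $x_\alpha^2+\alpha\beta W_{\alpha\beta}^2$ is positive.

Each level set $U=c'\in(0,c]$ meets every ray once, so it is an arc from $\{\alpha=0\}$ to $\{\beta=0\}$. Along this arc, $x$ is strictly monotone and goes from $0$ to $c'$. Thus the map is a diffeomorphism, and $x/\alpha$, $y/\beta$ and $\Phi$ are smooth and positive.

The form $\log(\alpha/x)\,dx+\log\Phi\,dU$ has exterior derivative
\begin{align*}
d\log\alpha\wedge dx-d\log(\alpha+\beta)\wedge dU=\Big(\frac{x_\beta}\alpha-\frac{U_\beta-U_\alpha}{\alpha+\beta}\Big)d\alpha\wedge d\beta=0\,.
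\end{align*}
Likewise $\log(\beta/y)\,dy+\log\Phi\,dU$ is closed. So there is a function $g$, vanishing at the origin together with its gradient, such that
\begin{align*}
g_{xx}=\log\frac{\alpha\Phi}x\,,\qquad g_{xy}=\log\Phi\,,\qquad g_{yy}=\log\frac{\beta\Phi}y\,.
\end{align*}
Then $xe^{g_{xx}}+ye^{g_{yy}}=U$. On $\{y=0\}$ we have $x=U=\alpha\Phi$, so $g_{xx}=0$ and $g=0$ there. The same holds on $\{x=0\}$, and hence $g=\int\!\!\int\log\Phi$. Since $dW=-x\,d\alpha/\alpha+y\,d\beta/\beta$, the two sides of \eqref{eq:envelope} have the same differential, and both vanish at the origin.
\end{proof}

Now fix a solid $\Omega$, and write its Green function with pole $0$ as $G=1/|\zeta|-\Phi$, with $\Phi$ harmonic. Let $\psi$ be the stream function of $\Phi$. It vanishes on the axis and satisfies $d\psi=r\Phi_\xi\,dr-r\Phi_r\,d\xi$. Then $dW=\Phi\,d\xi-\psi\,dr/r$ and $W(0)=0$ define a harmonic function with $\partial_1W=\Phi$, for which
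\begin{align*}
x=\alpha\Phi+\psi/2\,,\qquad y=\beta\Phi-\psi/2\,,\qquad U=1-|\zeta|G\,.
\end{align*}
For $\lambda<1$, the function $\lambda G(\lambda\zeta)$ is the Green function of $\Omega/\lambda\supset\Omega$. So $U$ is non-decreasing along rays. The function $\Phi+\zeta\cdot\nabla\Phi$ is thus non-negative, harmonic and positive at $0$, hence positive. Comparison with a half-space gives $1-U\leq C/|\zeta|$. Therefore Lemma~\ref{lem:hodograph} applies for every $c<1$.

The domain $\Omega_c=\{U<c\}$ has Green function $1/|\zeta|-\Phi/c$. Its stream function $\xi/|\zeta|-\psi/c$ equals $(y-x)/c$ on $\partial\Omega_c$. The flux through a cap is $2\pi$ times the increment of the stream function, so
\begin{align}
p=x/c\textrm{ parametrizes the circles of }\partial\Omega_c\textrm{ by harmonic measure.}\label{eq:harmonic}
\end{align}

\begin{lemma}\label{lem:boundary}
The function $\gamma=g/(xy)$ extends continuously to $\mathcal T_1$. The function
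\begin{align*}
f(p)=g(p,1-p)-\int_0^p\!\int_0^{1-p}\log(x+y)\,dy\,dx
\end{align*}
vanishes at $0$ and $1$ and satisfies $f''=2\log(r_\Omega/2)$.
\end{lemma}

\begin{proof}
The bound $1-U\leq C/|\zeta|$ gives $|\log\Phi|\leq C-\log(1-x-y)$. Since $\gamma(x,y)=\int_0^1\!\int_0^1\log\Phi(sx,ty)\,ds\,dt$, the first claim follows by dominated convergence.

By the formulas for the Hessian of $g$, the operator $(\partial_x-\partial_y)^2$ maps $g-\int\!\!\int\log(x+y)$ to $\log(\alpha\beta)=2\log(r/2)$. It remains to see that $r\to r_\Omega(p)$ as $(x,y)\to(p,1-p)$, for $0<p<1$. For a bounded solid, $\Phi$ is smooth up to the boundary and \eqref{eq:harmonic} also holds for $c=1$. For the cylinder of radius $a$, Fourier analysis gives
\begin{align}
\Phi=\frac2\pi\int_0^\infty\frac{K_0(ka)}{I_0(ka)}\,I_0(kr)\cos(k\xi)\,dk\,.\label{eq:cylinder}
\end{align}
Thus $\psi\to0$ as $|\xi|\to\infty$. It follows that $x\to0$ as $\xi\to+\infty$, and $y\to0$ as $\xi\to-\infty$. So $\zeta$ stays bounded as $(x,y)\to(p,1-p)$, and must approach the wall.
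\end{proof}

\subsection{Convergence of the arrays}

Put $F_\Omega(p)=f(p)/(p(1-p))$, a continuous function on $[0,1]$.

\begin{prop}\label{prop:converge}
Consider a sequence of solutions $\tau$ with $m\to\infty$ and
\begin{align*}
\max_a\big|F_\tau(a,m-a)-F_\Omega(a/m)\big|\longrightarrow0\,.
\end{align*}
Then $(F_\tau-F_{\tau^0})(a,b)-\gamma(a/m,b/m)\to0$ uniformly in $(a,b)$. Moreover $\tau_{1,1}/m\to\Phi(0)$ and $j_\tau\to J_\Omega$. In particular $\rho(J_\Omega)=\Phi(0)$.
\end{prop}

\begin{proof}
We first control the array, then identify the exit law of its walk at an inner level, and finally pass to the boundary.

\textit{The array.} Let $\tilde g$ be a smooth solution of \eqref{eq:pde} on a closed triangle, and let $B=xy(1-x-y)$. Because $\tilde g$ vanishes on the axes, replacing derivatives by differences in \eqref{eq:pde} makes an error $O(xy/m^2)$. Also $B_{xx}=-2y$ and $B_{yy}=-2x$. Hence, for fixed $\delta>0$ and large $m$, the array $\tau^{\tilde g+\delta B}$ is a supersolution and $\tau^{\tilde g-\delta B}$ is a subsolution.

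Apply this on $\mathcal T_1$ to the solution $\tilde g(x,y)=c^{-2}g(cx,cy)$, for which $\tilde g/(xy)=\gamma(cx,cy)$. Comparing a sum with an integral shows that the first claim holds when $a+b=m$. Lemma~\ref{lem:compare} and the maximum principle then bound $F_\tau-F_{\tau^0}$ from both sides at all $(a,b)$. Letting $\delta\to0$ and $c\to1$ proves the first claim. At $(1,1)$ it reads $\tau_{1,1}/m\to e^{\gamma(0,0)}=\Phi(0)$.

\textit{An inner level.} Fix $c<1$, and let $(A_c,\lfloor cm\rfloor-A_c)$ be the first point of the walk on level $\lfloor cm\rfloor$. Let $\lambda_c$ be a subsequential limit of the law of $A_c/(cm)$. Define $J\in\Cc$ by $\mu_J=c^{-1}\Phi(0)\lambda_c$. We claim that $J=J_{\Omega_c}$.

Let $Y$ be harmonic near $\overline{\Omega_c}$, with $Y(0)=0$. For small $\eps$, Lemma~\ref{lem:hodograph} applies to $W+\eps Y$ and gives solutions $g^\eps=xy\gamma^\eps$ on $\mathcal T_c$, depending smoothly on $\eps$. Apply Lemma~\ref{lem:compare} to $\tau$ and $\tau^{g^\eps+\delta B}$, and let $m\to\infty$ and then $\delta\to0$. We obtain
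\begin{align*}
(\gamma^\eps-\gamma)(0,0)\geq\int(\gamma^\eps-\gamma)\big(cp,c(1-p)\big)\,\lambda_c(dp)\,.
\end{align*}
This holds for both signs of $\eps$, so the two sides have the same derivative at $\eps=0$. On the left it is $\partial_1Y(0)/\Phi(0)$.

For fixed $(x,y)$, the right side of \eqref{eq:envelope} is stationary in $(\alpha,\beta)$. Hence $\dot g=\partial_\eps g^\eps|_{\eps=0}$ satisfies $\dot g_x-\dot g_y=Y$. Write $Y(p)$ for the value of $Y$ on the circle of $\partial\Omega_c$ with parameter $p$. Then $p\mapsto\dot g(cp,c(1-p))$ has derivative $cY(p)$, and \eqref{eq:green} gives
\begin{align*}
\partial_1Y(0)=\int\frac{\dot g(cp,c(1-p))}{c\,p(1-p)}\,\mu_J(dp)=-\int_0^1J(p)Y'(p)\,dp=\int Y\,dJ\,.
\end{align*}
Here $dJ$ is the derivative of $J$ extended by zero outside $[0,1]$. The identity also holds for constant $Y$. By dilation, it extends to all $Y$ harmonic in $\Omega_c$ and continuous on its closure.

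So $dJ$ is the derivative of harmonic measure with respect to the starting point, and it has no atoms. If $u:\Omega_c\to[0,1]$ is harmonic and $\bar u(p)$ is the mean of its boundary values on the circle $p$, then \eqref{eq:harmonic} yields
\begin{align*}
u(0)=\int_0^1\bar u\,dp\,,\qquad\partial_1u(0)=\int_0^1\bar u\,J'\,dp\,.
\end{align*}
As $J'$ is non-increasing, the largest value of $\partial_1u(0)$ given $u(0)=p$ is $J(p)$. This proves the claim.

\textit{The boundary.} Both coordinates of the walk are submartingales, and the square of their sum increases by at least $1$ in conditional mean at each step. Between the levels $\lfloor cm\rfloor$ and $m$, the expected number of steps is therefore at most $m^2-\lfloor cm\rfloor^2$. The expected total drift of the first coordinate is at most $m-\lfloor cm\rfloor$. Consequently
\begin{align*}
\limsup_{m\to\infty}\frac1m\mathbb E|A-A_c|\leq1-c+\sqrt{1-c^2}\,.
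\end{align*}
By compactness of bounded families of harmonic functions, $J_{\Omega_c}$ decreases to $J_\Omega$ as $c\uparrow1$. Letting $c\uparrow1$ thus gives $j_\tau\to J_\Omega$.
\end{proof}

\subsection{Values of the entropy}\label{subsec:values}

\begin{prop}\label{prop:entropy}
For every solid $\Omega$ and every $J\in\Cc$,
\begin{align*}
S(J)\leq\rho(J_\Omega)+2\int_0^1J(p)\log\frac{r_\Omega(p)}2\,dp\,,
\end{align*}
with equality if and only if $J=J_\Omega$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:boundary} and \eqref{eq:green}, the right side is $\Phi(0)-\int F_\Omega\,d\mu_J$. Let $\tau$ be the solution with $F_\tau(a,m-a)=F_\Omega(a/m)$. Using it in \eqref{eq:Sm} gives the inequality. It attains the infimum for $j_\tau$, and $j_\tau\to J_\Omega$, so equality holds at $J_\Omega$.

If $J\neq J_\Omega$, choose a continuous $\vartheta$ with $\int\vartheta\,d\mu_J>\int\vartheta\,d\mu_{J_\Omega}$, and use the boundary values $F_\Omega+\eps\vartheta$ instead. By Propositions~\ref{prop:ring}(3) and~\ref{prop:converge}, the derivative of $\tau_{1,1}/m$ in $\eps$ tends to $\int\vartheta\,d\mu_{J_\Omega}$ as $m\to\infty$ and $\eps\to0$ jointly. For small $\eps>0$ the resulting bound on $S(J)$ is therefore strictly smaller.
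\end{proof}

From now on, $J_*$ is the function $J_\Omega$ of the cylinder of radius $2$. By \eqref{eq:cylinder} and an integration by parts using $(K_0/I_0)'=-1/(kI_0^2)$,
\begin{align*}
\rho(J_*)=\frac1\pi\int_0^\infty\frac{K_0(k)}{I_0(k)}\,dk=\kappa_*\,.
\end{align*}
The function $e^{ik\xi}I_0(kr)$ is harmonic, which gives the formula for $\varphi$ in the introduction. Moving the starting point along the axis translates the exit law. Hence $J_*=J_{\nu_*}$, where $\nu_*$ is the law of $-\varphi'(\Xi)/(2\varphi(\Xi))$. The function $\varphi'/\varphi$ is continuous, and bounded by Harnack's inequality, so the support of $\nu_*$ is a compact interval.

Proposition~\ref{prop:entropy} says that $S\leq\kappa_*$, with equality only at $J_*$. By \eqref{eq:scaling},
\begin{align}
S(J)\leq\rho(J)\Big(1+\log\frac{\kappa_*}{\rho(J)}\Big)\,.\label{eq:maxentropy}
\end{align}
Combine upper semicontinuity on a compact set $\{\rho\leq C\}$ with \eqref{eq:maxentropy} outside it. For every $\eps>0$, this gives $c>0$ such that
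\begin{align}
S(J)\leq\kappa_*-c\big(\|J-J_*\|-\eps\big)_+\qquad\textrm{for all }J\in\Cc\,.\label{eq:gap}
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:pipes}]
Up to a shift of the columns, a row whose crossings form the set $A$ is the word $u_A$. So $Z_{m,k}(z)$ is the sum of the coefficients of $(\sum_bz^b\mathbf h_b)^k$ in the basis $(u_w)$. Take all $\Delta_a=1$. Then the matrix of each $u_w$ has between $1$ and $m!$ non-zero entries, all equal to $1$. The Perron vector is positive, so $Z_{m,k}(z)^{1/k}\to\sum_{b<m}z^b\tau_{1,b}$ as $k\to\infty$.

These boundary values are those of the cylinder of radius $2$. Parametrize the side $x=0$ of the triangle by $y=\xi\Phi(\xi)$, where $\xi\geq0$ runs along the axis. Since $\tau^0_{1,b}=m^b/b!$, Proposition~\ref{prop:converge} gives, uniformly in $b$,
\begin{align*}
\frac1m\log(z^b\tau_{1,b})=\int_0^{b/m}\log\frac z\xi\,dy+o(1)\,.
\end{align*}
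The integral is largest when its upper limit corresponds to $\xi=z$. Integrating by parts, it then equals $\int_0^z\Phi(\xi)\,d\xi$, which is the stated value by \eqref{eq:cylinder}.
\end{proof}

\section{From the ring to the line}\label{sec:line}

In this section we show that $S$ also counts reduced words in $\Sn$. Reduced words cannot be glued directly. Instead we glue arbitrary words, check that the result contains the desired reduced word, and delete the few superfluous letters.

A \textit{timed word} in a box $I\times[0,T]$ is a word on the alphabet $I$ together with increasing times in $[0,T]$. The volume $\Vol$ is the sum over words of the Lebesgue measure of the times. It is multiplicative over disjoint boxes, and the total volume is $e^{|I|T}$. Suppose that $\delta\leq1$ and that each element of $\mathcal A$ is obtained by inserting at most $\delta|I|T$ letters into an element of $\mathcal B$. Then
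\begin{align}
\Vol(\mathcal A)\leq\Vol(\mathcal B)\sum_{k\leq\delta|I|T}\frac{(|I|T)^k}{k!}\leq(e/\delta)^{\delta|I|T}\,\Vol(\mathcal B)\,.\label{eq:delete}
\end{align}

\subsection{Profiles}

A \textit{profile} is a function $h:\Z\to\R$ with increments in $[0,1]$. The letter $i$ acts on it by replacing $h(i)$ with $\max(h(i-1),h(i+1)-1)$; on a ring this is done at all translates of $i$. We write $h\uu$ for the result of a word $\uu$. This action never raises a profile. It is monotone and convex, and it commutes with suprema and with adding constants.

We use the profiles $h_p(y)=py$ and $h^x_\sigma(y)=x-D_\sigma(x,y)$. Note that $h^x_\id(y)=\min(x,y)$, and that a reduced word of $\sigma$ takes $h^x_\id$ to $h^x_\sigma$.

If $\uu$ is obtained from $\ww$ by keeping only the exchanges at $1,\ldots,m-1$, then
\begin{align}
(h\uu)(y)\leq\max\big((h\ww)(y),\ h(0),\ h(m)-m+y\big)\qquad(0\leq y\leq m)\,.\label{eq:restrict}
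\end{align}
Indeed, this always holds at $y=0$ and $y=m$. It is preserved by each letter, since the last two terms are profiles.

The next lemma is a quantitative form of the subword property of the Bruhat order~\cite{BB}.

\begin{lemma}\label{lem:subword}
Let $\uu$ be any word.
\begin{enumerate}
\item Let $\sigma\in\Sn$, and suppose that $h^x_\id\uu\leq h^x_\sigma+e(x)$ for all $x\in[n]$. Then there is $z\in\Sn$ with $\Inv(z)\leq2\sum_xe(x)$ such that any reduced word of $z$, followed by a suitable subword of $\uu$, is a reduced word of $\sigma$.
\item On the ring, let $j\in\Cc_m$ be integral, and suppose that $h_{a/m}\uu\leq h_{a/m}-j_a-2m$ for $0<a<m$. Then $\uu$ contains a reduced word of $t_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start from $\sigma$ and read $\uu$ backwards, performing a letter only when it removes an inversion. Let $z$ be the outcome. In this procedure the letter $i$ replaces $h^x(i)$ with $\min(h^x(i-1)+1,h^x(i+1))$. If a profile lies below $h^x$ after the letter $i$ has acted on it, then before that action it lay below the modified $h^x$. By induction, $h^x_\id-e(x)\leq h^x_z$, so $D_z(x,x)\leq e(x)$. We conclude with the inequality $\Inv(z)\leq\sum_y|z(y)-y|=2\sum_xD_z(x,x)$ of~\cite{DG}.

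(2) The same induction applies on the ring, and gives $z=\id$ when $e=0$. It thus suffices to show that $h^x_\id\uu\leq h^x_{t_j}$ for all $x$. For $0\leq a\leq m$, let $k_a$ be the profile with $k_a(0)=0$ which increases by $1$ at the sites of colour at most $a$, and is flat elsewhere. It is within $m$ of $h_{a/m}$, so $k_a\uu\leq k_a-j_a$; for $a=0$ and $a=m$ this is trivial.

Fix $x$ and $y$. Under $t_j$, each particle going from $(-\infty,x]$ to $(y,\infty)$ overtakes each particle going from $(x,\infty)$ to $(-\infty,y]$. So some $a$ separates the colours of these two groups, and for this $a$ we have $D_{t_j}(x,y)=k_a(x)-k_a(y)+j_a$. Since $h^x_\id\leq k_a+x-k_a(x)$, it follows that $(h^x_\id\uu)(y)\leq x-D_{t_j}(x,y)$.
\end{proof}

\subsection{Two block estimates}

Say that a timed word $\uu$ in $[m-1]\times[0,T]$ \textit{carries $J\in\Cc$ up to $\eps$} if
\begin{align*}
(h_p\uu)(y)\leq py-T\big(J(p)-\eps\big)\qquad\textrm{whenever }p,\ \frac ym\in[\eps,1-\eps]\,.
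\end{align*}
Inequality \eqref{eq:restrict} gives a criterion for this when $\uu$ is the restriction of a wider word $\ww$. It suffices that $T\|J\|\leq\eps^2m$ and that, for each such $p$, some profile $h$ satisfies
\begin{align}
|h-h_p|\leq\tfrac14\eps T\quad\textrm{and}\quad h\ww\leq h_p-T\big(J(p)-\tfrac34\eps\big)\qquad\textrm{on }[0,m]\,.\label{eq:criterion}
\end{align}
Write $S^\eta=\max(S,-1/\eta)$. The notation $o_\eta(1)$ stands for a function of $\eta$ alone which tends to $0$ with $\eta$.

\begin{lemma}\label{lem:upper}
Let $J\in\Cc$ and let $\eta>0$ be small. There is $\eps>0$ such that, for $m,T\geq1/\eps$, the timed words which carry $J$ up to $\eps$ have the following properties.
\begin{enumerate}
\item Each of them has at least $mT(\rho(J)-\eta)$ letters.
\item Those with at most $mT(\rho(J)+\eta)$ letters have volume at most $\exp\big(mT(S^\eta(J)+o_\eta(1))\big)$.
\end{enumerate}
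\end{lemma}

\begin{proof}
If $J=0$, use \eqref{eq:delete} and $S(0)=0$. Otherwise let $\hat p=\min(p,1-p)$ and $\tilde J(p)=\min(J(p),L\hat p)$, and let $j\in\Cc_m$ interpolate $\tilde J$. Fix $L\geq1$ so large that, for all large $m$,
\begin{align*}
\rho(j)\geq\rho(J)-\eta/2\,,\qquad S_m(j)\leq S^\eta(J)+\eta\,.
\end{align*}

Let $\uu$ carry $J$ up to $\eps$, and let it act on the ring of size $m$. We claim that
\begin{align}
(h_p\uu)(y)\leq py-T\tilde J(p)+\hat p\,N(y)\qquad\textrm{for all }p\in[0,1],\ y\in\Z\,,\label{eq:deficit}
\end{align}
where $N(y)=\lceil LT\rceil$ if $y$ is within $\eps m$ of $m\Z$, and $N(y)=\lceil\eps'T\rceil$ otherwise. Here $\eps'\geq\eps$ tends to $0$ with $\eps$. Near $m\Z$ the claim holds because $h_p\uu\leq h_p$. Elsewhere it is clear for $\hat p\geq\sqrt\eps$. For $p<\sqrt\eps$, convexity shows that $\uu$ lowers $h_p$ by at least $pT(\tilde J(\sqrt\eps)-\eps)/\sqrt\eps$. This suffices, since $\tilde J(p)\leq p\tilde J'(0)$ and $\tilde J(\sqrt\eps)/\sqrt\eps\to\tilde J'(0)\leq L$. The case $p>1-\sqrt\eps$ is symmetric.

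We remove the last term of \eqref{eq:deficit} by appending rounds numbered $k=\lceil LT\rceil,\ldots,2,1$. Round $k$ uses each letter $y$ with $N(y)\geq k$ once, in any order. By induction, \eqref{eq:deficit} holds after round $k$ with $\min(N,k-1)$ in place of $N$. So the completed word lowers every $h_p$ by $T\tilde J(p)$ at every site.

Put $\eta'=\eta/(1+\rho(J))$. Give one unit of time to each round $k\leq\lceil\eps'T\rceil$, and time $\eta'/(3L)$ to each of the others. The latter rounds have at most $3\eps m\lceil LT\rceil$ letters in total. For $\eps$ small, the rounds thus last at most $\eta'T$, contain at most $\eta mT/2$ letters, and have volume at least $e^{-\eta mT}$.

Now concatenate $M$ completed words. Rounding down the second differences of $MTj$ produces integral $j^{(M)}\in\Cc_m$ with $j^{(M)}_a\leq MTj_a-2m$ for $0<a<m$, and with $j^{(M)}/M\to Tj$. By Lemma~\ref{lem:subword}(2), the concatenation contains a reduced word of $t_{j^{(M)}}$. Counting letters as $M\to\infty$ proves (1).

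Let $\mathcal A$ be the set in (2). If all $M$ words come from $\mathcal A$, then at most $3\eta mMT$ letters are superfluous for large $M$. By \eqref{eq:delete} and Proposition~\ref{prop:ring}(1),
\begin{align*}
\big(\Vol(\mathcal A)e^{-\eta mT}\big)^M\leq e^{o_\eta(1)mMT}\,(1+\eta')^{m\rho(j^{(M)})}\exp\Big(mMT\,S_m\Big(\frac{j^{(M)}}{MT}\Big)\Big)\,.
\end{align*}
Take $M$-th roots and use the upper semicontinuity of $S_m$.
\end{proof}

\begin{lemma}\label{lem:tiles}
Let $\nu$ be normalized with $S(J_\nu)>-\infty$, and let $\eps>0$. For $n$ and $T$ large, there is a set of timed words in $[n-1]\times[0,T]$ of volume at least $\exp(nT(S(J_\nu)-\eps))$. Each word $\uu$ in it has at most $(1+\eps)nT$ letters and satisfies
\begin{align*}
x-(h^x_\id\uu)(y)\geq\min\Big(TD_\nu\Big(\frac{y-x}T\Big),\ x,\ n-y\Big)-\eps T\qquad(0\leq x,y\leq n)\,.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:S} and Proposition~\ref{prop:ring}(2), we can fix an arbitrarily large $m$, a large $t$ and an integral $j\in\Cc_m$ with $\|j/t-J_\nu\|\leq\eps/4$ and $W_t(j)\geq\exp(mt(S(J_\nu)-\eps/2))$. The loops of flux $j$ have $k=m\rho(j)\geq m$ letters.

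Each loop uses some letter at most $k/m$ times. After rotating the ring, at least $R_m(j)/m$ of them do so for the letter $0$. For these loops, record the positions of the letter $0$ in the word and the two colours exchanged each time. There are at most $(em^3)^{k/m}$ records. Keep only the loops with the most frequent one.

Cut such a loop into runs, each letter $0$ forming a run by itself. There are at most $3k/m$ runs. Give a run of $k_i$ letters a time window of length $k_it/k$, and call the resulting timed words \textit{tiles}. Each loop contributes the volume
\begin{align*}
\prod_i\frac{(k_it/k)^{k_i}}{k_i!}\geq\frac{(et/k)^k}{\prod_iek_i}\geq(em)^{-3k/m}\,\frac{t^k}{k!}\,.
\end{align*}
Hence the tiles have volume at least $W_t(j)e^{-O(t\log m)}$.

Let $n'=m\lfloor n/m\rfloor$. On a ring of size $n'$, place arbitrary tiles side by side, and colour the sites $m$-periodically. All tiles use their letter $0$ in the same time windows, and exchange the same colours there. So each segment of $m$ sites evolves exactly as it would on the small ring. In particular, the profile counting colours at most $a$ is lowered by $j_a$ at every site.

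Stack $\lfloor T/t\rfloor$ such rows. The resulting word lowers $h_{a/m}$ by at least $\lfloor T/t\rfloor j_a-2m$. By convexity, it lowers every $h_p$ by at least $T(J_\nu(p)-\eps/2)$ for large $T$. Since $h^x_\id(y)\leq x+p(y-x)$ for all $p$, it takes $h^x_\id$ below $x-TD_\nu((y-x)/T)+\eps T/2$. Finally, remove the letter $0$ of the large ring and apply \eqref{eq:restrict}. This changes the volume only by a factor $e^{O(T)}$.
\end{proof}

\subsection{Permutations with a given displacement law}\label{subsec:given}

One more estimate is needed for particles which travel unusually far.

\begin{lemma}\label{lem:merge}
For $z\in\Sn$, $T\geq1$ and $0<\eps\leq1$, the timed reduced words of $z$ of duration $\eps T$ have volume at least
\begin{align*}
\prod\frac{c\,\eps}{(1+(x'-x)/T)^2}\,.
\end{align*}
The product is over the pairs of particles $x<x'$ inverted by $z$, and $c>0$ is an absolute constant.
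\end{lemma}

\begin{proof}
Take a dyadic decomposition of $\Z$ with a uniformly random offset. At stage $k=1,2,\ldots$, put the particles of each block of size $2^k$ in their final relative order. Give this stage the time $w_k=\frac14\eps T\min(2^k/T,T/2^k)$, so that $\sum w_k\leq\eps T$.

In each block, stage $k$ merges two halves without changing their internal order. The ways to do so are the standard tableaux of a shape whose hooks are at most $2^k$. By the hook length formula, each letter of this stage contributes a factor at least $w_k/2^k=\frac\eps4\min(1,T/2^k)^2$ to the volume. An inverted pair $x<x'$ is exchanged after stage $k$ with probability at most $(x'-x)/2^k$. Averaging the logarithm of the bound over the offset gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solid}]
The inequality and its case of equality are Proposition~\ref{prop:entropy}. Let $\sigma$ satisfy \eqref{eq:law}, and put $J=J_\nu$. By Stirling's formula, it remains to prove that the timed reduced words of $\sigma$ of duration $T$ have volume $\exp(nT(S(J)+o(1)))$.

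The function $D_\sigma(x,y)-(x-y)_+$ is non-negative, Lipschitz in both variables, and decreases as $y$ moves away from $x$. So the convergence in \eqref{eq:law} is uniform in $u$, and also uniform over starting points within any fixed multiple of $T$ from $X$.

\textit{Upper bound.} Fix $\eta$, and take an $\eps$ for which Lemma~\ref{lem:upper} holds with both $\eta$ and $\eta^2$. Cut the sites into blocks of width $m=\lceil T/\eps^2\rceil$. Since $h_p=\sup_x(h^x_\id-(1-p)x)$, every reduced word $\ww$ of $\sigma$ satisfies
\begin{align*}
(h_p\ww)(y)=py-\inf_x\big(D_\sigma(x,y)+p(y-x)\big)\,.
\end{align*}
For $p\in[\eps,1-\eps]$, the terms with $|y-x|\geq T/\eps$ are at least $T\geq TJ(p)$. For the other terms, we use \eqref{eq:law} and $D_\nu(u)+pu\geq J(p)$. Thus \eqref{eq:criterion} holds in all but $o(n/m)$ blocks, and there the restriction of $\ww$ carries $J$ up to $\eps$.

Each of these blocks has at least $mT(1-\eta^2)$ letters, out of $nT$ in total. So at most a fraction $2\eta$ of them have more than $mT(1+\eta)$ letters. Choose the exceptional blocks in at most $2^{n/m}$ ways, bound their volumes by $e^{mT}$, and apply Lemma~\ref{lem:upper}(2) to the others. The letters outside the blocks contribute $e^{o(nT)}$. Letting $\eta\to0$ gives the upper bound.

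\textit{Lower bound.} We may assume that $S(J)>-\infty$. Let $\uu$ be a word from Lemma~\ref{lem:tiles}, and let $e(x)=\max_y(h^x_\id\uu-h^x_\sigma)(y)$. Then $e(x)\leq\frac32\eps T$ for all but $o(n)$ values of $x$, and always $e(x)\leq D_\sigma(x,x)$.

Among the particles counted by $D_\sigma(x,x)$, at most $LT$ move by at most $LT$ sites. By \eqref{eq:law}, the others contribute $O(nT/L)$ to $\sum_xD_\sigma(x,x)$. As $L$ is arbitrary, $\sum_xe(x)\leq2\eps nT$ for large $n$. So Lemma~\ref{lem:subword}(1) provides a permutation $z$ with at most $4\eps nT$ inversions.

Every pair inverted by $z$ is inverted by $\sigma$. The sum of $x'-x$ over the pairs inverted by $\sigma$ is $\frac12\sum_y(\sigma(y)-y)^2=O(nT^2)$. Using $\log(1+s)\leq\sqrt s$ and the Cauchy--Schwarz inequality, Lemma~\ref{lem:merge} gives the timed reduced words of $z$ of duration $\eps T$ a volume at least $\exp(-O(\sqrt\eps)nT)$.

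Placing one of them before $\uu$ gives a word of duration $(1+\eps)T$ which contains a reduced word of $\sigma$ and at most $5\eps nT$ other letters. Apply \eqref{eq:delete} and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mallows}]
The number $\Inv(\sigma)$ is a sum of independent truncated geometric variables, so $(1-q)T\to1$ in probability. The bound $\mathbb P(|\sigma(y)-y|\geq k)\leq2q^k$ of~\cite{BP} shows that $\sum_y(\sigma(y)-y)^2/(nT^2)$ is tight.

Counting inversions between the particles up to $x$ and the others, $\mathbb P(D_\sigma(x,y)=k)$ is proportional to $q^{k(y-x+k)}\binom y{x-k}_q\binom{n-y}k_q$. The ratio of the terms $k+1$ and $k$ is
\begin{align*}
q^{2k+1+y-x}\,\frac{(1-q^{x-k})(1-q^{n-y-k})}{(1-q^{k+1})(1-q^{k+1+y-x})}\,,
\end{align*}
which decreases in $k$. Let $x$ and $n-x$ be much larger than $1/(1-q)$, and let $(1-q)(y-x)\to u$ and $(1-q)k\to d$. The ratio then tends to $1/((e^d-1)(e^{d+u}-1))$, which crosses $1$ at $d=\log(1+e^{-u})=D_\nu(u)$. So \eqref{eq:law} holds in probability, and Theorem~\ref{thm:solid} gives the limit.

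Here $J_\nu(p)=-p\log p-(1-p)\log(1-p)$. Taking for $\Omega$ the unit ball,
\[
\log\kappa(\nu)\leq\int_0^1J_\nu(p)\log\big(p(1-p)\big)\,dp=\frac{\pi^2}6-\frac52\,.\qedhere
\]
\end{proof}

\section{Uniform reduced words}\label{sec:uniform}

In this section we prove Theorem~\ref{thm:uniform}. The endpoint of the word is now unknown, so we must first find blocks in which it carries a flux.

\subsection{Systems of comparable width and duration}\label{subsec:closed}

Fix $K\geq1$, let $T\to\infty$, and consider timed reduced words of duration $T$ in $\mathcal S_m$, where $m=\lfloor KT\rfloor$. Put $Q=[0,1]\times[0,K]$. To a word we attach two objects. The first is
\begin{align*}
D(t,x,y)=\frac1TD_{\sigma(tT)}\big(\lfloor xT\rfloor,\lfloor yT\rfloor\big)\,,
\end{align*}
where $\sigma(tT)$ is the permutation at time $tT$. The second is the measure $\theta$ on $Q$ with mass $T^{-2}$ at the rescaled time and place of each letter.

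The function $D$ is monotone in each variable and $\theta(Q)\leq K^2$. So these pairs form a precompact set, for local $L^1$ convergence and weak convergence. The \textit{exponent} of a limit point $(D,\theta)$ is the infimum, over its neighbourhoods, of $\limsup T^{-2}\log\Vol$.

\begin{prop}\label{prop:exponent}
Let $(D,\theta)$ be a limit point with finite exponent. Then $D$ is continuous, and convergence to $(D,\theta)$ implies uniform convergence to $D$. There is a measurable map $(t,y)\mapsto J_{t,y}\in\Cc$ such that $\theta=\rho(J_{t,y})\,dt\,dy$ and, for every rational $x/K\in[0,1]$,
\begin{align}
\partial_tD(t,x,y)\leq J_{t,y}\big(-\partial_yD(t,x,y)\big)\qquad\textrm{almost everywhere in }Q\,.\label{eq:HJ}
\end{align}
The exponent is at most $\int_QS(J_{t,y})\,dt\,dy$.
\end{prop}

\begin{proof}
If $\theta$ had a singular part, nearby words would have at least $bT^2$ letters in a finite union of boxes of area $\delta$, with $b>0$ fixed and $\delta$ arbitrarily small. The exponent would be at most $K+b\log(e\delta/b)$ for all small $\delta$. So $\theta$ has a density.

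Each letter raises $\sum_yD_\sigma(x,y)$ by at most $1$, and a difference of profiles is $1$-Lipschitz. Hence changing one value $D_\sigma(x,y)$ by $d$ takes at least $d^2$ letters. This gives the continuity and the uniform convergence.

For fixed $x$ we have $0\leq\partial_tD\leq\theta$ and $0\leq-\partial_yD\leq1$. So $D(\cdot,x,\cdot)$ is in $W^{1,1}$, and is almost everywhere differentiable in the $L^1$ sense~\cite[Section~6.1]{EvG}. Monotonicity in $t$ and $y$ upgrades this to ordinary differentiability. Put $p_x=-\partial_yD$ and $j_x=\partial_tD$. At almost every $(t,y)$, let $J_{t,y}$ be the least element of $\Cc$ lying above the points $(p_x,j_x)$, for $x/K$ rational. These points include $(0,0)$ and $(1,0)$, and \eqref{eq:HJ} holds by construction.

Fix such a point $(t,y)$ and $\eps>0$. The upper hull of finitely many points $(p_x,j_x)$ is within $\eps/2$ of $J_{t,y}$ on $[\eps,1-\eps]$. Consider boxes centred at $(t,y)$ with a fixed, sufficiently small ratio of duration to width. For each $p$, take as $h$ the corresponding convex combination of two profiles $h^x$ at the starting time of the box. By differentiability and convexity, \eqref{eq:criterion} holds after recentring, once the box is small and the word is close to $(D,\theta)$. So the restriction of the word to the box carries $J_{t,y}$ up to $\eps$. By Lemma~\ref{lem:upper}(1), the density of $\theta$ is at least $\rho(J_{t,y})$ almost everywhere.

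The reverse inequality is where reducedness is used. Let $x_a=aK/k$ for $0\leq a\leq k$, and write $D_a,p_a,j_a$ for the corresponding functions. At most $(K^2/k+o(1))T^2$ letters exchange two particles from the same interval $(x_aT,x_{a+1}T]$. In the limit, the rescaled number of the other inversions at time $t$ is $\sum_a\int D_a\,(p_{a+1}-p_a)\,dy$. Its derivative in $t$ is
\begin{align*}
\int_0^K\sum_a\big(j_a(p_{a+1}-p_a)-p_a(j_{a+1}-j_a)\big)\,dy=\int_0^K\sum_a(j_a+j_{a+1})(p_{a+1}-p_a)\,dy\leq\int_0^K\rho(J_{t,y})\,dy\,.
\end{align*}
The integration by parts is justified by mollifying in $(t,y)$, since $D$ does not depend on $t$ outside $0<y<K$. Letting $k\to\infty$ gives $\theta(Q)\leq\int_Q\rho(J)$. Hence $\theta=\rho(J)\,dt\,dy$.

Finally fix $\eta>0$. Almost every point is a Lebesgue point of $\rho(J)$ and of $S^\eta(J)$. For small boxes $B$ as above around such a point, Lemma~\ref{lem:upper}(2) bounds the volume of the restrictions of nearby words by
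\begin{align*}
\exp\Big(T^2\int_B\big(S^\eta(J)+o_\eta(1)\big)\Big)\,.
\end{align*}
A single ratio of duration to width works outside a set of small measure. By Vitali's covering theorem, finitely many disjoint such boxes cover all of $Q$ except an area $\eta^2$. Multiply the bounds, use the total volume on the remaining area, and let $\eta\to0$.
\end{proof}

By compactness, we obtain the usual upper bound of Varadhan's lemma. Let $\Psi$ be a functional which is bounded above, and upper semicontinuous at the limit points of finite exponent. Then
\begin{align}
\limsup_{T\to\infty}\frac1{T^2}\log\int e^{T^2\Psi}\,d\Vol\leq\sup\Big(\Psi(D,\theta)+\int_QS(J)\Big)\,,\label{eq:varadhan}
\end{align}
where the integral is over reduced words and the supremum is over these limit points.

\begin{proof}[Proof of Corollary~\ref{cor:schubert}]
Macdonald's identity~\cite[(6.11)]{macdonald} states that $\mathfrak S_\sigma(1,\ldots,1)=\frac1{\ell!}\sum i_1\cdots i_\ell$, summed over the reduced words $(i_1,\ldots,i_\ell)$ of $\sigma$. So $\sum_\sigma\mathfrak S_\sigma(1,\ldots,1)$ is the integral in \eqref{eq:varadhan} with $K=1$, $T=n$ and $\Psi=\int\log y\,d\theta$. By \eqref{eq:maxentropy}, $S(J)+\rho(J)\log y\leq\kappa_*y$. The supremum is therefore at most $\kappa_*/2$.
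\end{proof}

\subsection{Straight lines}\label{subsec:lines}

Write $D_*=D_{\nu_*}$. Define the \textit{defect} of $\sigma\in\Sn$ at scale $T$ by
\begin{align*}
\delta_T(\sigma)=\frac1n\sum_{x=1}^n\int\min\Big(1,\ \Big|\frac1TD_\sigma\big(x,x+\lfloor uT\rfloor\big)-D_*(u)\Big|\Big)\,\nu_*(du)\,.
\end{align*}
The defect of a word is that of its endpoint.

\begin{lemma}\label{lem:stable}
For every $\eta>0$ there is $c\in(0,1)$ such that, for every $K$, the timed reduced words of Section~\ref{subsec:closed} satisfy
\begin{align*}
\int\exp\big(c\,mT(\delta_T-\eta)_+\big)\,d\Vol\leq\exp\big(mT(\kappa_*+o(1))\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
Consider a limit point of finite exponent, and let $\mathcal E=K^{-1}\int_Q\|J-J_*\|$. We show that its limiting defect is at most $C\sqrt{\mathcal E}$, for an absolute constant $C$. By \eqref{eq:gap}, a defect larger than $\eta$ then forces $\int_QS(J)\leq K(\kappa_*-c)$, and the lemma follows from \eqref{eq:varadhan}. We may assume that $\mathcal E\leq1$.

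For $x\in[0,K]$, let $\Delta(x,y)=D(1,x,y)-D_*(y-x)$. Put $J_{t,y}=J_*$ for $y\notin[0,K]$. Along a line of speed $u$, \eqref{eq:HJ} bounds the derivative of $D$ by $\max_p(J_{t,y}(p)-up)\leq D_*(u)+\|J_{t,y}-J_*\|$. Integrate along almost every such line, for every rational $x/K$, and use continuity in $x$. For each $u$ and almost every $x$, this gives
\begin{align*}
\Delta(x,x+u)\leq\int_0^1\|J_{t,x+ut}-J_*\|\,dt\,.
\end{align*}
The right side has mean at most $\mathcal E$ over $x\in[0,K]$.

Let $e(x)=\sup_y\Delta(x,y)_+$. By monotonicity, the supremum may be restricted to $y-x$ in the support of $\nu_*$. Since $\Delta$ is Lipschitz, a grid of speeds with mesh $\sqrt{\mathcal E}$ gives $\int_0^Ke\leq CK\sqrt{\mathcal E}$.

For the opposite bound we count inversions. Let $\mu$ be the limiting measure, of mass $K$, of the pairs $(x,y)$ of initial and final positions. Let $\mu_*$ be the image of $dx\,\nu_*(du)$ under $(x,u)\mapsto(x,x+u)$. Both have Lebesgue measure on $[0,K]$ as first marginal. We have $\int D(1,x,y)\,d\mu=\theta(Q)$ and $\int D_*(y-x)\,d\mu_*=K\kappa_*$. Repeating the system periodically and using Fubini's theorem,
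\begin{align*}
\int D(1,x,y)\,d\mu_*=\iint(y-x-u)_+\,d\mu\,\nu_*(du)=\iint(u-y+x)_+\,d\mu\,\nu_*(du)=\int D_*(y-x)\,d\mu\,,
\end{align*}
because $y-x$ and $u$ are both centred. Therefore
\begin{align*}
\int\Delta\,d(\mu+\mu_*)=\theta(Q)-K\kappa_*\geq-2K\mathcal E\,.
\end{align*}
It follows that $\int|\Delta|\,d\mu_*\leq3\int_0^Ke+2K\mathcal E$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
We first count the words, and then identify the trajectories. Let $N_\ell$ be the number of reduced words of length $\ell$.

\textit{Lower bound.} The law $\nu$ of $V$ has $J_\nu=J_*/\kappa_*$, so $\kappa(\nu)=\kappa_*$ by \eqref{eq:scaling}. Fix $\eps>0$, let $(V_x)$ be independent copies of $V$, and order the particles according to the values $x+(1+\eps)V_x\ell/n$. By the law of large numbers, suitable outcomes have displacement law $\nu$ and $\ell'\sim(1+\eps)\ell$ inversions. Since $N_{\ell'}\leq N_\ell\,n^{\ell'-\ell}$, Theorem~\ref{thm:solid} gives $N_\ell\geq(\kappa_*n+o(n))^\ell$ after letting $\eps\to0$.

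\textit{Upper bound.} Let $T=\ell/(\kappa_*n)$, and consider timed reduced words of duration $T$ with $\ell$ letters. Fix a large $K$, and divide the particles into groups of $m=\lfloor KT\rfloor$ consecutive ones, with fewer than $m$ left over. The exchanges within a group form a timed reduced word in $\mathcal S_m$. Call all remaining exchanges \textit{external}, and let $E$ be their number.

Call a particle \textit{special} if it is left over, or takes part in more than $\sqrt KT$ exchanges, or starts within $2\sqrt KT+1$ of the end of a group. For large $n$ there are at most $8n/\sqrt K$ special particles, and every external exchange involves one.

The timed word is determined by three pieces of data: the set of special particles, the words of the groups, and a list giving the time, a special particle and its direction for each external exchange. This list is a timed word on an alphabet of size at most $16n/\sqrt K$. The encoding leaves all times unchanged, so volumes are bounded by the product of the volumes of the pieces.

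Let $\sigma$ be the endpoint, and let $\sigma'$ be obtained by placing the endpoints of the groups side by side. The positions of a particle in $\sigma$ and $\sigma'$ differ by at most its number of external exchanges. Hence $\sum_y\max_x|D_\sigma-D_{\sigma'}|(x,y)\leq2E$, and so $nT\delta_T(\sigma)\leq nT\delta_T(\sigma')+2E$. Up to $o(1)$, the defect of $\sigma'$ is the average of the defects of the groups. By Lemma~\ref{lem:stable},
\begin{align*}
\int\exp\big(c\,nT(\delta_T-\eta)_+\big)\,d\Vol\leq2^n\exp\Big(nT\Big(\kappa_*+\frac{16e^2}{\sqrt K}+o(1)\Big)\Big)\,.
\end{align*}
Here $c$ does not depend on $K$, which is arbitrary. Each word has volume $T^\ell/\ell!=(e/(\kappa_*n))^\ell e^{o(\ell)}$, and $\kappa_*nT=\ell$. We conclude that $N_\ell=(\kappa_*n+o(n))^\ell$. We also conclude that at most $(\kappa_*n)^\ell e^{-c\eta\ell+o(\ell)}$ reduced words have defect larger than $2\eta$.

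\textit{Trajectories.} Fix $0\leq s<t\leq1$. The steps $\lfloor s\ell\rfloor$ and $\lfloor t\ell\rfloor$ cut a reduced word into three reduced words. Applying the two conclusions above to these factors shows that the middle one has defect tending to $0$ in probability, at scale $(t-s)T$. The support of $\nu_*$ is an interval. So the Lipschitz and monotonicity properties of $D_\sigma$ imply that the last condition of \eqref{eq:law} holds for this factor, with the law of $V$ and uniformly in $u$.

Let $Y_t$ be the rescaled displacement in the statement. The position of $X$ at step $\lfloor s\ell\rfloor$ is uniform and independent of the word. Also, $D_\sigma(x',y)-D_\sigma(x,y)$ counts the particles of $(x,x']$ which end beyond $y$. Taking difference quotients, we find that $Y_t-Y_s$ converges in distribution to $(t-s)V$.

Any subsequential limit of $(Y_t,Y_1)$ thus has $\mathbb EY_t^2=t^2\,\mathbb EV^2$, $\mathbb EY_1^2=\mathbb EV^2$ and $\mathbb E(Y_1-Y_t)^2=(1-t)^2\,\mathbb EV^2$. These force $\mathbb E(Y_t-tY_1)^2=0$, which gives the finite-dimensional convergence.

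Finally, in a reduced word with endpoint $\sigma$, a particle going from $x$ to $y$ takes part in exactly $2D_\sigma(x,y)+y-x$ exchanges. Apply this to $k$ consecutive factors of equal length. Since $V$ is bounded, with probability tending to $1$ the path $Y$ varies by at most $C/k$ on each of them. So the convergence is uniform.
\end{proof}

\section{Conclusion and open questions}\label{sec:conclusion}

We have computed the entropy of reduced words in terms of harmonic measure, and found the motion of the particles when the endpoint is free. Three problems remain open in our approach.

\subsection{Reduced words of a Mallows permutation}

Theorem~\ref{thm:solid} counts the reduced words of a given permutation, but does not describe them. The argument of Section~\ref{sec:uniform} does not apply, because it uses that $J_*$ maximizes $S$ at every point of space and time.

\begin{conj}
Along any sequence with displacement law $\nu$, the particles of a uniform reduced word follow straight lines, in the sense of Theorem~\ref{thm:uniform}.
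\end{conj}

For a Mallows permutation, the displacements would then be logistic at every intermediate time, as they are in a Mallows process.

\subsection{Laws which do not come from solids}

By Harnack's inequality, the law attached to a solid has bounded support. The logistic law would require a domain whose boundary reaches the origin.

\begin{question}
Can the notion of solid be extended so that equality in Theorem~\ref{thm:solid} is attained for every $\nu$ of finite variance? Is there a closed form for the logistic law?
\end{question}

\subsection{Complete sorting networks}

When $\ell$ is of order $n^2$, the ends of the row matter, and the local state should be a solid which varies in space and time. A formal computation, which we have not used, supports this. Let $\Omega$ be the complement of a plane with a circular hole of radius $1$. Then $r_\Omega(p)=1/\sin(\pi p)$ and $J_\Omega(p)=\frac12\sin(\pi p)$. This is the flux of the arcsine law of~\cite{dauvergne}, and our formula gives $\kappa=e/(2\pi)$. Combined with the semicircle law of~\cite{AHRV} for the positions of the letters, it predicts $(\sqrt e\,n/4+o(n))^{\binom n2}$ sorting networks, in agreement with Stanley's formula~\cite{stanley}.

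\begin{question}
For $0<t<1$, which family of solids describes a uniform reduced word of length $t\binom n2$? It should pass from the cylinder to the perforated plane as $t$ goes from $0$ to $1$.
\end{question}

\end{document}
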